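# The Edwards–Anderson model in high dimension: the Parisi formula on every regular graph of large degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the free energy of the nearest-neighbour Edwards–Anderson spin glass on $\mathbb Z^d$ converges, as $d\to\infty$, to the Parisi formula for the Sherrington–Kirkpatrick model, at every temperature and external field. The same holds uniformly over all $D$-regular graphs, with error $O(D^{-1/65})$. Both statements follow from a variational formula for arbitrary variance profiles with small entries. The proof uses the multi-species interpolation of Barra, Contucci, Mingione and Tantari, with every site treated as its own species.

## 1. Introduction

Let $V$ be a set of $N$ sites, let $A$ be a symmetric $V\times V$ matrix with nonnegative entries and zero diagonal, and let $h\in\mathbb R^V$. With independent standard Gaussians $g_{ij}$, put
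$$
F(A,h)=\frac1N\,\mathbb E\log\sum_{\sigma\in\{\pm1\}^V}\exp\Big(\sum_{i<j}\sqrt{A_{ij}}\,g_{ij}\sigma_i\sigma_j+\sum_ih_i\sigma_i\Big).
$$
The Sherrington–Kirkpatrick (SK) model has $A_{ij}=\beta^2/(N-1)$ and a constant field. Its limiting free energy $F_{\rm SK}(\beta,h)$ is given by the Parisi formula [G, T06]. The Edwards–Anderson (EA) model has $A_{ij}=\beta^2/(2d)$ for neighbours in $\mathbb Z^d$, and $A_{ij}=0$ otherwise.

A basic tenet of spin glass theory is that SK is the $d\to\infty$ limit of EA. Parisi's lecture notes [Pa] list the convergence of the free energy among the facts that can be proved. I know of no published proof covering low temperatures, and the results below do not give one.

### Previous results

* **Kac models.** Franz and Toninelli [FT] proved convergence to SK as the interaction range diverges, for kernels with nonnegative Fourier transform. The Fourier transform of the normalized nearest-neighbour kernel reaches $-1$.
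* **Random and treelike graphs.** Convergence is known for random graphs of large degree [GT, DMS]. For extremal cuts of locally treelike regular graphs, [EMS] gives a one-sided bound under a no-overlap-gap hypothesis.
* **Finitely many species.** For positive semidefinite block profiles, Barra, Contucci, Mingione and Tantari [BCMT] proved the "ziggurat" upper bound, and Panchenko [P15] proved it sharp. Without positivity, Mourrat [M] proved an upper bound, and Bates and Sohn [BS] proved a lower bound for balanced models. Chen, Issa and Mourrat [CIM] solved the zero-field case and showed that balanced models reduce to one species (see also Ho [Ho]). Boursier and Mourrat [BM] treated external fields, and Chen, Ho and Issa [CHI] treated vector spins. In these works the number of species is fixed and each species has macroscopic size.
* **Sparse profiles.** Hachem [Ha] computed the free energy for general sparse profiles at high temperature.

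The EA model is not close to a model with finitely many species. For fixed $d$, a positive fraction of the eigenvalues of the normalized adjacency matrix of a large torus lie below $-1/2$.

### New results

**Theorem 1.** For all $\beta>0$ and $h\in\mathbb R$ there is $C=C(\beta,h)$ with the following property. If $P$ is a symmetric stochastic matrix of any size, with zero diagonal and entries at most $1/D$, then
$$|F(\beta^2P,h)-F_{\rm SK}(\beta,h)|\le C D^{-1/65}.$$

**Corollary.** On a finite simple $D$-regular graph, give the edges couplings $\beta J_{ij}/\sqrt D$, where the $J_{ij}$ are i.i.d. from a fixed law with mean $0$, variance $1$ and finite third absolute moment. The following hold uniformly over all such graphs as $D\to\infty$.

1. The free energy is $F_{\rm SK}(\beta,h)+O(D^{-1/65})$. In particular, the infinite-volume EA free energy on $\mathbb Z^d$ is $F_{\rm SK}(\beta,h)+O(d^{-1/65})$.
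2. With $\mathsf P_*=\lim_{\beta\to\infty}F_{\rm SK}(\beta,0)/\beta\approx0.763$,
$$\mathbb E\max_\sigma\sum_{\text{edges }ij}J_{ij}\sigma_i\sigma_j=(\mathsf P_*+o(1))\,N\sqrt D.$$
3. For Gaussian couplings, let $c_{ij}$ be the Gibbs mean of $\sigma_i\sigma_j$. The average of $\mathbb E c_{ij}^2$ over the edges tends to the second moment of the Parisi measure.

The exponent is not optimized. These results do not decide whether there is a phase transition in any fixed dimension.

Theorem 1 comes from a formula for general profiles. Fix an integer $k\ge2$ and put $\zeta_\ell=\ell/k$. A *path* is a vector $q$ with $0\le q_1\le\dots\le q_{k-1}$. It is *positive* if $q_1>0$. We set $q_0=0$. Products and functions of vectors are taken coordinatewise, and
$$\langle f\rangle=\langle f_\ell\rangle=\frac1k\sum_{\ell=1}^{k-1}f_\ell .$$
The one-spin Parisi functional is $\Phi_h(q)=\varphi_0(h)-q_{k-1}/2$, where $\varphi_{k-1}=\log\cosh$ and, for a standard Gaussian $z$,
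$$\varphi_{\ell-1}(y)=\zeta_\ell^{-1}\log\mathbb E\exp\big(\zeta_\ell\,\varphi_\ell(y+\sqrt{q_\ell-q_{\ell-1}}\,z)\big).$$
Its Legendre transform in the variable $\log q$ is
$$\Psi_h(w)=\sup_{q\text{ positive path}}\Big\{\Phi_h(q)+\tfrac12\langle w\log q\rangle\Big\}.$$
For a family $\pi=(\pi_i)_{i\in V}$ of positive paths bounded by $1$, define
$$
b_i=\sum_jA_{ij}\pi_j,\qquad w_i=\pi_ib_i,\qquad
\mathcal Z(\pi)=\sum_i\Big[\Psi_{h_i}(w_i)-\tfrac12\langle w_i\log b_i\rangle+\tfrac14\langle w_i\rangle\Big].
$$

**Theorem 2.** For each $L\ge1$ there are $C$ and $k_0$ such that the following holds for $k\ge k_0$. Suppose that the row sums $s_i$ of $A$ lie in $(0,L]$, that $|h_i|\le L$, and that $A_{ij}\le Lk^{-13}$. Then
$$\Big|F(A,h)-\log2-\frac1{4N}\sum_is_i-\frac1N\inf_\pi\mathcal Z(\pi)\Big|\le Ck^{-1/5}.$$

### Method

The idea taken from [BCMT] is to give each species its own increasing path of Gaussian fields, all driven by one common sequence $(\zeta_\ell)$. We do this with one species per site. Two ingredients replace the positivity of $A$ and the largeness of the species.

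* Lemma 3 shows that the overlaps in the neighbourhoods of the sites synchronize, using only that $A$ has small entries and bounded row sums. The recent concentration estimates of [AL, BM] use symmetries of the configuration space that are absent here.
* Lemma 4 shows that $\Phi_h$ is concave in $\log q$ for every $h$. Concavity in $q$ holds at $h=0$ [CIM, Ho] but fails for large $h$ [M].

The upper bound then follows from a contact-point argument in the spirit of [M]. The lower bound is a cavity argument in the spirit of [ASS, CM, CIM].

Throughout, $A$ and $h$ satisfy the hypotheses of Theorem 2, $k$ is large, and $\kappa=k^{-13}$. The constants $C$ and those in $O(\cdot)$ depend only on $L$. We will use
$$\sum_jA_{ij}^2\le L^2\kappa,\qquad \operatorname{tr}A^2+\operatorname{tr}A^4\le CN\kappa .$$

## 2. The interpolating system

### 2.1 The recursion

Let $\omega_1,\dots,\omega_k$ be independent, and let $X$ be a function of them. Put $X_k=X$ and
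$$X_{\ell-1}=\zeta_\ell^{-1}\log\mathbb E_{\omega_\ell}e^{\zeta_\ell X_\ell}.$$
Let $Q$ be the probability measure with density $\prod_\ell e^{\zeta_\ell(X_\ell-X_{\ell-1})}$. Write $Q_\ell$, $\operatorname{Var}_\ell$ and $\operatorname{Cov}_\ell$ for conditional moments under $Q$ given $\omega_1,\dots,\omega_\ell$. Let $Q^{(\ell)}$ be the law of two samples from $Q$ that share $\omega_1,\dots,\omega_\ell$ and are conditionally independent given these.

Below, $X$ is Lipschitz in its Gaussian coordinates and its other coordinates take finitely many values. This justifies all differentiations and integrations by parts.

Let $\partial$ be a directional derivative in external parameters, or in Gaussian coordinates of $\omega_1,\dots,\omega_r$. Backward induction gives $\partial X_r=Q_r[\partial X]$ and
$$
\partial^2X_r=Q_r[\partial^2X]+\sum_{\ell>r}\zeta_\ell\,Q_r\big[(Q_\ell\partial X-Q_{\ell-1}\partial X)^2\big]\ \ge\ Q_r[\partial^2X]+\frac1k\operatorname{Var}_r(\partial X).\tag{1}
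$$

Suppose that $X=X^\circ+\sqrt a\,zf-af^2/2$, where $z$ is a standard Gaussian coordinate of $\omega_r$, the function $f$ is bounded, and $X^\circ,f$ do not depend on $(a,z)$. Put $f_\ell=Q_\ell f$, so that $\partial_zX_r=\sqrt a f_r$. Integration by parts and (1) give
$$Q_{r-1}[zf]=\sqrt a\,Q_{r-1}\Big[\zeta_rf_r^2+\sum_{\ell>r}\zeta_\ell(f_\ell^2-f_{\ell-1}^2)\Big].$$
Summing by parts,
$$Q_{r-1}[\partial_aX]=-\frac1{2k}\sum_{\ell=r}^{k-1}Q_{r-1}[f_\ell^2].\tag{2}$$

### 2.2 The model

Let $\eta_i$ be Bernoulli$(\rho)$, let $\sigma_i$ be uniform signs, and let $g_{ij},z_{i\ell}$ be standard Gaussians, all independent. Take
$$\omega_1=(\eta,g,z_{\cdot1}),\qquad\omega_\ell=z_{\cdot\ell}\quad(1<\ell<k),\qquad\omega_k=\sigma.$$
Put $x_i=\eta_i\sigma_i$. For $t\ge0$ and $a=(a_{i\ell})_{i\in V,\,1\le\ell<k}$ with nonnegative entries, let
$$
X=\sum_{i<j}\Big(\sqrt{tA_{ij}}\,g_{ij}x_ix_j-\frac{tA_{ij}}2x_i^2x_j^2\Big)+\sum_ih_ix_i+\sum_{i,\ell}\Big(\sqrt{a_{i\ell}}\,z_{i\ell}x_i-\frac{a_{i\ell}}2x_i^2\Big).
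$$
Define $G(t,\rho,a)=X_0$ and $q_{i\ell}=\sum_{r\le\ell}a_{ir}$. Then $G(0,1,a)=\sum_i\Phi_{h_i}(q_i)$.

Let $Z$ be the partition function defining $F(A,h)$. Gaussian concentration gives
$$0\le k\log\mathbb EZ^{1/k}-\mathbb E\log Z\le\frac1{2k}\sum_{i<j}A_{ij},$$
and therefore
$$NF(A,h)=N\log2+\tfrac14\sum_is_i+G(1,1,0)+O(N/k).\tag{3}$$

For two samples write $u_i=x_ix_i'$. For $1\le \ell\le k$ set
$$m_{i\ell}=Q_\ell x_i,\qquad p_{i\ell}=Q[m_{i\ell}^2]=Q^{(\ell)}[u_i].$$
We write $m_\ell,p_\ell$ for the corresponding vectors in $\mathbb R^V$, and $p_i=(p_{i\ell})_{\ell<k}$. Since $m_{i\ell}$ is a martingale in $\ell$, each $p_i$ is a path bounded by $1$. By (2),
$$
\partial_{a_{ir}}G=-\frac1{2k}\sum_{\ell=r}^{k-1}p_{i\ell}\in[-\tfrac12,0],\qquad
\partial_tG=-\tfrac14\big\langle Q^{(\ell)}[u\cdot Au]\big\rangle\le0.\tag{4}
$$

### 2.3 Synchronization of local overlaps

Define
$$S=\sum_i\Big\langle Q^{(\ell)}\big|(Au)_i-(Ap_\ell)_i\big|\Big\rangle .$$
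Since $Q^{(\ell)}[u\cdot Au]-p_\ell\cdot Ap_\ell=Q^{(\ell)}[u\cdot A(u-p_\ell)]$, we have
$$\big|\partial_tG+\tfrac14\langle p_\ell\cdot Ap_\ell\rangle\big|\le S/4.\tag{5}$$
Let $H_\ell$ be the Hessian of $G$ in the $N$ variables $(a_{i\ell})_{i\in V}$.

**Lemma 3.** Suppose that all $a_{i\ell}\ge\underline a>0$, and put $\mathcal D=\langle\operatorname{tr}(A^2(H_\ell+\underline a^{-1}I))\rangle$. Then $\mathcal D\ge0$ and, for all $t$ and $\rho$,
$$S\le CN\Big(k^{-1/2}+k\sqrt{\kappa/\underline a}\Big)+Ck^{3/2}\sqrt{N\mathcal D}.$$

*Proof.* Put $\dot p_\ell=p_{\ell+1}-p_\ell\ge0$ for $1\le\ell<k$. Telescoping gives $\langle(A\dot p_\ell)_i\rangle\le L/k$.

*Step 1.* We first prove a bound of the kind familiar from stochastic localization [El]:
$$Q_\ell[\operatorname{Cov}_{\ell+1}(x)]\preceq(k^2/\underline a)\,I.\tag{6}$$
For $\ell=k-1$ the left side vanishes. Otherwise, the conditional density of $z=z_{\cdot,\ell+1}$ is proportional to $e^{-\Lambda}$, where $\Lambda=|z|^2/2-\zeta_{\ell+1}X_{\ell+1}$. Integration by parts gives $Q_\ell[\nabla^2\Lambda]=Q_\ell[\nabla\Lambda\nabla\Lambda^{\mathsf T}]\succeq0$. Hence $Q_\ell[\nabla^2X_{\ell+1}]\preceq kI$.

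On the other hand, (1) gives $\nabla^2X_{\ell+1}\succeq k^{-1}B\operatorname{Cov}_{\ell+1}(x)B$, with $B=\operatorname{diag}(\sqrt{a_{i,\ell+1}})$. This proves (6).

*Step 2.* For $v\in[-1,1]^V$, the law of total variance, Cauchy–Schwarz and (6) give
$$\operatorname{Var}_\ell\Big(\sum_jA_{ij}v_jx_j\Big)\le L\sum_jA_{ij}\,Q_\ell\big[(m_{j,\ell+1}-m_{j\ell})^2\big]+L^2k^2\kappa/\underline a.$$
Write $u-m_\ell^2=(x-m_\ell)x'+m_\ell(x'-m_\ell)$. Under $Q^{(\ell)}$ the two samples are conditionally independent, so we may apply this bound with $v=x'$ and with $v=m_\ell$. We obtain
$$Q^{(\ell)}\big|(A(u-m_\ell^2))_i\big|\le2\big(L(A\dot p_\ell)_i+L^2k^2\kappa/\underline a\big)^{1/2}.\tag{7}$$

*Step 3.* Let $Y_\ell=(\partial_{a_{i\ell}}X)_{i\in V}$ for $\ell<k$, and $Y_k=0$. The Hessian of $X$ in $(a_{i\ell})_i$ is diagonal, with entries $-(2Y_{i\ell}+x_i^2)/(4a_{i\ell})$. As $Q[Y_{i\ell}]\le0$, inequality (1) yields
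$$\operatorname{Cov}_Q(Y_\ell)\preceq k(H_\ell+\underline a^{-1}I).\tag{8}$$
In particular $\mathcal D\ge0$.

For $\ell\le k-2$, put $\nu_\ell=Q_\ell[m_{\ell+1}^2]$. Applying (2) at $r=\ell+1$ and $r=\ell+2$ and subtracting gives
$$\nu_\ell=-2k\,Q_\ell[Y_{\ell+1}-Y_{\ell+2}].$$
The vector $\nu_\ell$ has mean $p_{\ell+1}$. The vector $\nu_\ell-m_\ell^2$ is nonnegative and has mean $\dot p_\ell$. From
$$m_\ell^2-p_\ell=(\nu_\ell-p_{\ell+1})+\dot p_\ell-(\nu_\ell-m_\ell^2)$$
and Cauchy–Schwarz, we deduce
$$
\sum_iQ\big|(A(m_\ell^2-p_\ell))_i\big|\le2\sum_i(A\dot p_\ell)_i+2k\sqrt N\sum_{r=\ell+1}^{\ell+2}\big(\operatorname{tr}(A^2\operatorname{Cov}_QY_r)\big)^{1/2}.\tag{9}
$$
For $\ell=k-1$ the left side is at most $LN$, and this level has weight $1/k$.

Now average (7) and (9) over $\ell$, using (8) and the concavity of the square root. ∎

## 3. Concavity of the one-spin functional in $\log q$

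Let $p^\circ(q,h)$ be the path $p$ for a single site with $t=0$ and $\rho=1$. By (4),
$$\partial_{q_\ell}\Phi_h=-p^\circ_\ell/(2k).$$
Thus $\Phi_h$ is nonincreasing in each coordinate, and
$$|\Phi_h(q)-\Phi_h(q')|\le\tfrac12\langle|q-q'|\rangle,\qquad\Phi_h(q)\le|h|+2-\frac{q_{k-1}}{2k}.\tag{10}$$
For the second bound, compare $q$ with $(0,\dots,0,q_{k-1})$, and use $\cosh y\le e^{|y|}$ and $\mathbb Ee^{c|z|}\le2e^{c^2/2}$. In particular, $\Psi_h$ is finite on paths.

**Lemma 4.** For every $h\in\mathbb R$, the function $\Phi_h$ is concave in $\log q$. Consequently, for all positive paths $q$ and $b$,
$$\Phi_h(q)\le\Phi_h(b)-\tfrac12\big\langle p^\circ(b,h)\,b\log(q/b)\big\rangle.\tag{11}$$

*Proof.* By continuity we may assume that the paths are strictly increasing. The Hessian of $-2k\Phi_h$ in the variables $\log q_\ell$ is the symmetric matrix
$$q_\ell q_j\,\partial_{q_j}p^\circ_\ell+\mathbf 1_{\ell=j}\,q_\ell p^\circ_\ell .$$
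Following the strategy of [CIM], we show that its off-diagonal entries are nonpositive and its row sums are nonnegative. It is then diagonally dominant, hence positive semidefinite. It suffices to prove
$$
\text{(a) }\ \partial_{q_j}p_\ell^\circ\le0\ \text{ for }j<\ell,\qquad
\text{(b) }\ 2\sum_jq_j\partial_{q_j}p^\circ_\ell+h\,\partial_hp_\ell^\circ\ge0,\qquad
\text{(c) }\ h\,\partial_hp^\circ_\ell\le2p^\circ_\ell .
$$
Indeed, (b) and (c) give $\sum_jq_j\partial_{q_j}p^\circ_\ell+p^\circ_\ell\ge0$. Monotonicity properties like (a) go back to [P05].

*A PDE representation.* Put $T=q_{k-1}$ and $\tau=q_\ell$. For a positive step function $\gamma$ on $[0,T]$ and $\lambda>0$, let $n(s,y)$ and $U(s,y)$ solve
$$
\mathcal Ln=0,\quad n(T,y)=\tanh(\lambda y);\qquad\qquad\mathcal LU=0,\quad U(\tau,y)=n(\tau,y)^2,
$$
on $[0,T]$ and $[0,\tau]$ respectively. Here
$$\mathcal L=\partial_s+\tfrac12\partial_y^2+\gamma n\,\partial_y .$$
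On each interval where $\gamma$ is constant, the Cole–Hopf formula expresses $n$ and $U$ as tilted Gaussian averages. So they are bounded and continuous, as are all their $y$-derivatives, and $|n|\le1$.

Let $\zeta(s)=\zeta_j$ on $[q_{j-1},q_j)$. For $(\gamma,\lambda)=(\zeta,1)$ these tilted averages are the transitions of $Q$, so $U(0,h)=p^\circ_\ell(q,h)$. Rescaling $(s,y)\mapsto(\lambda^2s,\lambda y)$ shows that
$$U(0,h)=p^\circ_\ell(\lambda^2q,\lambda h)\quad\text{for the data }(\lambda\zeta,\lambda).\tag{12}$$

*Signs.* Primes denote $y$-derivatives. The function $n$ is odd, and $U$ is even and nonnegative. Differentiating the equations gives
$$(\mathcal L+\gamma n')n'=0,\qquad(\mathcal L+3\gamma n')n''=0,\qquad(\mathcal L+\gamma n')U'=0.$$
The maximum principle on the line gives $n'\ge0$. On the half-line $y\ge0$, applied to the odd functions $n,n'',U'$, it gives
$$n\ge0,\qquad n''\le0,\qquad U'\ge0.$$
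In particular $n-yn'\ge0$ for $y\ge0$.

*Proof of (a) and (b).* Let $\tilde n,\tilde U$ correspond to data $\tilde\gamma\ge\gamma$ and $\tilde\lambda\ge\lambda$. On $y\ge0$,
$$(\mathcal L+\gamma\tilde n')(\tilde n-n)=-(\tilde\gamma-\gamma)\tilde n\tilde n'\le0,$$
so $\tilde n\ge n$ there. It follows that $\mathcal L(\tilde U-U)=(\gamma n-\tilde\gamma\tilde n)\tilde U'\le0$ on the whole line, with nonnegative terminal value. Hence $\tilde U\ge U$.

Increasing $q_j$ with $j<\ell$ decreases $\zeta(\cdot)$ and leaves $T$ and $\tau$ unchanged. This proves (a). By (12), $p_\ell^\circ(\lambda^2q,\lambda h)$ is nondecreasing in $\lambda$. This proves (b).

*Proof of (c).* Let $R=2U-yU'$, so that $R'=U'-yU''$. For $y>0$,
$$\mathcal LR=-U''-\gamma(n-yn')U'\le-U''\le R'/y.$$
Also $R(s,0)\ge0$ and $R(\tau,y)=2n(n-yn')\ge0$.

Take $K>\sup\gamma$ and $\epsilon>0$, and put $R_\epsilon=R+\epsilon e^{K(\tau-s)}(1+y^2)$. Then $(\mathcal L-y^{-1}\partial_y)R_\epsilon<0$ for $y>0$, and $R_\epsilon\to\infty$ as $y\to\infty$. A negative minimum of $R_\epsilon$ on $[0,\tau]\times[0,\infty)$ would have $s<\tau$ and $y>0$. At such a point the right time derivative and $R_\epsilon''$ are nonnegative, while $R_\epsilon'=0$. This is a contradiction.

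Letting $\epsilon\to0$ gives $R\ge0$ for $y\ge0$, and hence everywhere, since $R$ is even. At $(0,h)$ this is (c). ∎

## 4. The upper bound

**Proposition 5.** For every $\pi$, we have $G(1,1,0)\le\mathcal Z(\pi)+CNk^{-1/2}$.

*Proof.* Put $\varepsilon=k^{-8}$. For $t\in[0,1]$ and $a$ with positive entries, define
$$
J(t,a)=G(t,1,a)+\frac{1-t}2\sum_i\big\langle w_i\log(q_i+\tfrac1k)\big\rangle+\frac\varepsilon2\sum_i\langle\log a_i-a_i\rangle,\qquad M(t)=\max_aJ(t,a).
$$
By (4), $G$ is bounded above. The last term of $J$ therefore confines the maximizers to a compact subset of the open orthant, uniformly in $t$. So $M$ is Lipschitz, and for almost every $t$ we have $M'(t)=\partial_tJ(t,a)$ at any maximizer $a$.

At $t=0$ use (10) and the definition of $\Psi$. At $t=1$ take $a\equiv\varepsilon$ and use (4). This gives
$$M(0)\le\sum_i\Psi_{h_i}(w_i)+N/k,\qquad M(1)\ge G(1,1,0)-CN/k.\tag{13}$$

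Fix $t\in(0,1)$ and a maximizer $a$. Set
$$\tilde p_{i\ell}=\frac{(1-t)w_{i\ell}}{q_{i\ell}+1/k}\in(0,Lk],\qquad\theta_{i\ell}=\frac\varepsilon{a_{i\ell}}-\varepsilon,\qquad\theta_{ik}=0.$$
The first-order conditions are
$$\sum_{\ell=r}^{k-1}(p_{i\ell}-\tilde p_{i\ell})=\theta_{ir}\ge-\varepsilon.\tag{14}$$

*Step 1: synchronization at the maximizer.* By (14), $\varepsilon/a_{ir}\le k$, so $a_{ir}\ge k^{-9}$. The second-order condition then gives
$$H_r\preceq\operatorname{diag}\Big(\frac{Lk^2}2+\frac{\varepsilon}{2ka_{ir}^2}\Big)\preceq Ck^9I.$$
With $\underline a=k^{-9}$ we get $\mathcal D\le CNk^9\kappa=CNk^{-4}$. Lemma 3 yields
$$S\le CNk^{-1/2}.\tag{15}$$

*Step 2: replacing $p$ by $\tilde p$.* We first show that $\tilde p_i$ is almost nondecreasing. Drop the index $i$ and let $2\le\ell<k$. By (14) and the monotonicity of $p$,
$$\tilde p_{\ell-1}-\tilde p_\ell\le2\theta_\ell-\theta_{\ell-1}-\theta_{\ell+1}\le2\varepsilon/a_\ell .$$
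By the monotonicity of $w$,
$$\tilde p_{\ell-1}-\tilde p_\ell\le\tilde p_{\ell-1}\frac{a_\ell}{q_\ell+1/k}\le Lk^2a_\ell .$$
The geometric mean of these two bounds is $\sqrt{2L}\,k^{-3}$. Hence $\hat p_{i\ell}=\tilde p_{i\ell}+\ell\sqrt{2L}\,k^{-3}$ defines a path.

By (14), $\sum_{\ell=r}^{k-1}(\hat p_{i\ell}-p_{i\ell})\le C/k$ for every $r$. In particular $\hat p_i\le C$. Summation by parts gives $\langle f\hat p_i\rangle\le\langle fp_i\rangle+Cf_{k-1}/k$ for every path $f$. Applying this twice,
$$\langle\tilde p_i\tilde p_j\rangle\le\langle\hat p_i\hat p_j\rangle\le\langle p_i\hat p_j\rangle+C/k\le\langle p_ip_j\rangle+C/k.\tag{16}$$

*Step 3: the substitute for positivity of $A$.* The inequality $y\ge1+\log y$ gives, at every level,
$$\tilde p_i\tilde p_j\ge\pi_i\pi_j\Big(1+\log\frac{\tilde p_i}{\pi_i}+\log\frac{\tilde p_j}{\pi_j}\Big).$$
Multiplying by $A_{ij}\ge0$ and summing,
$$\sum_{i,j}A_{ij}\langle\tilde p_i\tilde p_j\rangle\ge\sum_i\Big\langle w_i\Big(1+2\log\frac{(1-t)b_i}{q_i+1/k}\Big)\Big\rangle.$$
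Combine this with (5), (15) and (16). The terms in $\log(q_i+1/k)$ cancel in $\partial_tJ$, leaving
$$M'(t)\le-\tfrac14\sum_i\langle w_i\rangle-\tfrac12\sum_i\big\langle w_i\log((1-t)b_i)\big\rangle+CNk^{-1/2}$$
for almost every $t$. Integrate using $\int_0^1\log(1-t)\,dt=-1$, and apply (13). ∎

## 5. The lower bound

We need a standard type of Gaussian comparison.

**Lemma 6.** Let $\mu$ be a probability measure on a countable set. Let $W_0,W_1$ be independent centered Gaussian fields on that set, with covariances $c_0,c_1$ bounded in absolute value by $K$. Put
$$\overline W_j(y)=W_j(y)-\tfrac12c_j(y,y),\qquad Z_j=\mu[e^{\overline W_j}],\qquad d\mu_j=Z_j^{-1}e^{\overline W_j}\,d\mu.$$
For every function $f$ of two points with $|f|\le1$,
$$|\mathbb E\log Z_1-\mathbb E\log Z_0|+|\mathbb E\mu_1^{\otimes2}f-\mathbb E\mu_0^{\otimes2}f|\le C_K\big(\mathbb E\mu_1^{\otimes2}|c_1-c_0|\big)^{1/2}.$$

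*Proof.* Define $\overline W_s,Z_s,\mu_s$ in the same way from $W_s=\sqrt s\,W_1+\sqrt{1-s}\,W_0$. Let $c=c_1-c_0$, and let double subscripts indicate replicas. Gaussian integration by parts gives
$$
\frac d{ds}\mathbb E\log Z_s=-\tfrac12\mathbb E\mu_s^{\otimes2}c,\qquad
\frac d{ds}\mathbb E\mu_s^{\otimes2}f=\mathbb E\mu_s^{\otimes4}\big[f_{12}(c_{12}-2c_{13}-2c_{23}+3c_{34})\big].
$$
Both are at most $8\,\mathbb E\mu_s^{\otimes2}|c|$ in absolute value.

Each positive or negative moment of $e^{\overline W_s(y)}$ is bounded in terms of $K$. By Jensen's inequality, so is each such moment of $Z_s$. Hölder's inequality then gives $\mathbb E\mu_1^{\otimes2}[(d\mu_s^{\otimes2}/d\mu_1^{\otimes2})^2]\le C_K$. Conclude by Cauchy–Schwarz and $c^2\le2K|c|$. ∎

We also use the cascade representation of the recursion ([PT]; [T11, §§14.2–14.3]), with $\eta$ frozen. Let $(v_\alpha)_{\alpha\in\mathbb N^{k-1}}$ be the Ruelle cascade weights with parameters $\zeta_1,\dots,\zeta_{k-1}$. Attach an independent copy of the Gaussian part of $\omega_\ell$ to each tree vertex of depth $\ell$. Let $X(\sigma,\alpha)$ be $X$ evaluated along the branch leading to $\alpha$, and let $\Gamma$ be the probability measure proportional to $v_\alpha e^{X(\sigma,\alpha)}$. Write $\alpha\wedge\alpha'$ for the depth of the last common ancestor. Then, for $0\le\ell<k$,
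$$
X_0=\mathbb E\log\sum_{\alpha,\sigma}2^{-N}v_\alpha e^{X(\sigma,\alpha)},\qquad
\mathbb E\,\Gamma^{\otimes2}\big[f(\sigma,\sigma')\mathbf 1_{\alpha\wedge\alpha'=\ell}\big]=\frac1kQ^{(\ell)}f.\tag{17}
$$

**Proposition 7.** We have $G(1,1,0)\ge\inf_\pi\mathcal Z(\pi)-CNk^{-1/5}$.

*Proof.* We increase the density of occupied sites while keeping the mean interaction strength at each site fixed. Let
$$\rho_0=k^{-1/4},\qquad\rho\in[\rho_0,1],\qquad t=1/\rho\le k^{1/4}.$$
Let $\underline a=k^{-2}$, and take all $a_{i\ell}$ in $[\underline a,2\underline a]$. Then $q_{i\ell}\le2/k$.

*Step 1: the derivative in $\rho$.* Let $G_\eta$ be the value of the recursion with $\eta$ frozen. Then $G=k\log\mathbb Ee^{G_\eta/k}$. Under $Q$, the law of $\eta$ is tilted by $e^{G_\eta/k}$. Conditionally on $\eta$, the measures $Q$ and $Q^{(\ell)}$, $\ell\ge1$, are those of the frozen system.

Let $\Delta_i$ be the change in $G_\eta$ when $\eta_i$ goes from $0$ to $1$. By (2), removing the Gaussian terms that involve site $i$ changes $G_\eta$ by at most half the sum of their variances. Hence $|\Delta_i|\le Ct$, and
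$$Q\big(\eta_i=1\mid(\eta_j)_{j\ne i}\big)=\frac{\rho e^{\Delta_i/k}}{1-\rho+\rho e^{\Delta_i/k}}=\rho\,(1+O(t/k))\le2\rho.\tag{18}$$
Differentiating the Bernoulli weights gives
$$\partial_\rho G=\frac k\rho\sum_iQ\big[\eta_i(1-e^{-\Delta_i/k})\big]=\sum_iQ[\Delta_i\mid\eta_i=1]+O(Nt^2/k).\tag{19}$$

Define
$$\pi_{i\ell}=Q[m_{i\ell}^2\mid\eta_i=1].$$
Each $\pi_i$ is a path bounded by $1$. It is positive because, by (1), $m_{i1}$ is strictly increasing in $z_{i1}$ when $\eta_i=1$. Let $b_i,w_i$ be associated with $\pi$ as in Section 1. By (18),
$$t\,p_{i\ell}=\pi_{i\ell}+O(t/k),\qquad t(Ap_\ell)_i=b_{i\ell}+O(t/k).\tag{20}$$

*Step 2: the cavity at one site.* Put
$$\delta_i(\eta)=\Big\langle Q^{(\ell)}\big[\,|t(Au)_i+q_{i\ell}-b_{i\ell}|\ \big|\ \eta\big]\Big\rangle .$$
By (18) and (20),
$$\sum_iQ[\delta_i\mid\eta_i=1]\le Ct^2S+CNt/k.\tag{21}$$

Freeze an $\eta$ with $\eta_i=1$ and $t(A\eta)_i\le3L$. Let $X^{-i}$ be $X$ with $\eta_i$ replaced by $0$. Let $\mu$ be the probability measure on pairs $(\sigma,\alpha)$ proportional to $v_\alpha\exp(X^{-i}(\sigma,\alpha)+h_i\sigma_i)$. Define
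$$
W_1=\sigma_i\Big(\sum_j\sqrt{tA_{ij}}\,g_{ij}(\alpha)x_j+\sum_\ell\sqrt{a_{i\ell}}\,z_{i\ell}(\alpha)\Big),\qquad
W_0=\sigma_i\sum_\ell\sqrt{b_{i\ell}-b_{i,\ell-1}}\;z'_\ell(\alpha).
$$
Here $g_{ji}=g_{ij}$, and the $z'$ are new standard Gaussians on the tree. Both fields are independent of $\mu$.

When $\alpha\wedge\alpha'=\ell\ge1$, the two covariances are $u_i(t(Au)_i+q_{i\ell})$ and $u_ib_{i\ell}$. When $\alpha\wedge\alpha'=0$, both vanish. They are bounded by $3L+1$. By (17),
$$\Delta_i=\log\cosh h_i+\mathbb E\log Z_1,\qquad\mathbb E\mu_1^{\otimes2}|c_1-c_0|=\delta_i(\eta).$$

With $W_0$ in place of $W_1$, site $i$ and the other sites depend on disjoint sets of coordinates, so the recursion factorizes. Thus (17) gives
$$\log\cosh h_i+\mathbb E\log Z_0=\Phi_{h_i}(b_i),\qquad
\mathbb E\mu_0^{\otimes2}[u_i\mathbf 1_{\alpha\wedge\alpha'=\ell}]=\frac1k\,p^\circ_\ell(b_i,h_i).$$
Apply Lemma 6 conditionally on $\mu$, with $f=u_i\chi(\alpha\wedge\alpha')$ for an arbitrary deterministic $\chi$ bounded by $1$. Averaging over $\mu$ and optimizing over $\chi$, we obtain
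$$|\Delta_i-\Phi_{h_i}(b_i)|+\Big\langle\big|Q^{(\ell)}[u_i\mid\eta]-p^\circ_\ell(b_i,h_i)\big|\Big\rangle\le C\sqrt{\delta_i(\eta)}.\tag{22}$$

If instead $t(A\eta)_i>3L$, the left side of (22) is at most $Ct$. By (18), conditionally on $\eta_i=1$, the other $\eta_j$ are stochastically dominated by independent Bernoulli$(\min(1,2\rho))$ variables. Chebyshev's inequality therefore bounds the conditional probability of this event by $2t\kappa$.

Average over $\eta$, sum over $i$, and use (21). This gives
$$
\sum_i\Big(\big|Q[\Delta_i\mid\eta_i=1]-\Phi_{h_i}(b_i)\big|+\big\langle|\pi_i-p^\circ(b_i,h_i)|\big\rangle\Big)\le Ct\sqrt{NS}+CN\sqrt{t/k}.\tag{23}
$$

*Step 3: using concavity.* By definition,
$$\Psi_{h_i}(w_i)-\tfrac12\langle w_i\log b_i\rangle=\sup_q\Big\{\Phi_{h_i}(q)+\tfrac12\langle\pi_ib_i\log(q/b_i)\rangle\Big\}.$$
The expression in braces is at least $-L/2$ at $q=b_i$. By (10) and $\log y\le2\sqrt y$, it is at most $L+2-q_{k-1}/(2k)+\sqrt{Lq_{k-1}}$. So we may restrict the supremum to $q\le Ck^2$. Replacing $q$ by $q+1/k$, we may also assume $q\ge1/k$, at a cost of at most $1/k$.

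On this range, $b_i|\log(q/b_i)|\le C\log k$. Inequality (11) now gives
$$\Psi_{h_i}(w_i)-\tfrac12\langle w_i\log b_i\rangle\le\Phi_{h_i}(b_i)+C\log k\,\big\langle|\pi_i-p^\circ(b_i,h_i)|\big\rangle+1/k.\tag{24}$$

By (5) and (20),
$$-t^2\partial_tG=\tfrac14\sum_i\langle w_i\rangle+O(t^2S+Nt/k).$$
The total derivative of $G(1/\rho,\rho,a)$ in $\rho$ is $\partial_\rho G-t^2\partial_tG$. Combining the last display with (19), (23) and (24),
$$
\frac d{d\rho}G(1/\rho,\rho,a)\ge\inf\mathcal Z-C\log k\,\Big(t\sqrt{NS}+N\sqrt{t/k}\Big)-Ct^2\Big(S+\frac Nk\Big).\tag{25}
$$

*Step 4: averaging over $a$.* Let the $a_{i\ell}$ be independent, with density proportional to $(y-\underline a)^2(2\underline a-y)^2$ on $[\underline a,2\underline a]$. Let $\xi_{i\ell}$ be the logarithmic derivative of this density at $a_{i\ell}$. The $\xi_{i\ell}$ are independent and centered, with variance $C\underline a^{-2}$.

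Let $\nabla_\ell G$ be the gradient in $(a_{i\ell})_i$. Its norm is at most $\sqrt N$ by (4). Integrating by parts,
$$\mathbb E_a\operatorname{tr}(A^2H_\ell)=-\mathbb E_a\big[(A^2\xi_{\cdot\ell})\cdot\nabla_\ell G\big]\le C\underline a^{-1}\sqrt{N\operatorname{tr}A^4}\le CNk^2\sqrt\kappa .$$
Hence $\mathbb E_a\mathcal D\le CNk^{-4}$, and Lemma 3 gives $\mathbb E_aS\le CNk^{-1/2}$.

Since $1\le t\le k^{1/4}$, the mean of the error in (25) is at most $CN\rho^{-1}k^{-1/4}\log k$. Jensen's inequality in the recursion gives $X_0\ge\mathbb EX$, so $G(1/\rho_0,\rho_0,a)\ge-CN\rho_0$. Integrating (25) over $[\rho_0,1]$ and using (4),
$$G(1,1,0)\ge\mathbb E_aG(1,1,a)\ge(1-\rho_0)\inf\mathcal Z-CNk^{-1/4}\log^2k.$$
By (4), $G(1,1,0)\le G(0,1,0)\le LN$. The last display therefore shows that $\inf\mathcal Z\le CN$. So dropping the factor $1-\rho_0$ costs at most $CNk^{-1/4}$. ∎

**Proof of Theorem 2.** Combine (3) with Propositions 5 and 7. ∎

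## 6. Constant row sums

For $s>0$, let
$$\mathfrak z_k(s,h)=\inf_{\bar\pi}\Big\{\Psi_h(s\bar\pi^2)-\tfrac12\langle s\bar\pi^2\log(s\bar\pi)\rangle+\tfrac14\langle s\bar\pi^2\rangle\Big\},$$
where the infimum is over single positive paths bounded by $1$.

**Lemma 8.** We have $\inf\mathcal Z\ge\sum_i\mathfrak z_k(s_i,h_i)$. Equality holds if $s_i$ and $h_i$ do not depend on $i$.

*Proof.* Given $\pi$, use the path $\bar\pi_i=\sqrt{w_i/s_i}\le1$ in the definition of $\mathfrak z_k(s_i,h_i)$. This gives
$$\mathcal Z(\pi)-\sum_i\mathfrak z_k(s_i,h_i)\ge\frac14\sum_i\Big\langle w_i\log\frac{s_i\pi_i}{b_i}\Big\rangle .$$
At each level, the symmetry of $A$ and Jensen's inequality for $y\log y$, with weights $A_{ij}/s_i$, give
$$\sum_jw_j\log\pi_j=\sum_i\pi_i\sum_jA_{ij}\pi_j\log\pi_j\ge\sum_i\pi_ib_i\log\frac{b_i}{s_i}.$$
So the right side of the first display is nonnegative. When $s_i$ and $h_i$ are constant, taking all the $\pi_i$ equal gives the reverse inequality. ∎

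**Proof of Theorem 1.** Let $L=\max(1,\beta^2,|h|)$ and $k=\lfloor D^{1/13}\rfloor$. Both free energies are bounded in terms of $L$, so we may assume $k\ge k_0$. By Theorem 2 and Lemma 8,
$$\big|F(\beta^2P,h)-\log2-\beta^2/4-\mathfrak z_k(\beta^2,h)\big|\le Ck^{-1/5}.$$
The number $\mathfrak z_k(\beta^2,h)$ does not depend on $P$ or on $N$. The same bound therefore holds, with the same $k$, for all sufficiently large complete graphs, and hence for $F_{\rm SK}(\beta,h)$. Subtracting the two bounds proves the theorem. ∎

**Proof of the Corollary.**

1. For Gaussian couplings, apply Theorem 1 to the normalized adjacency matrix. For general couplings, replace them by Gaussians one at a time, as in [CH]. The third derivative of $\log Z$ in a single $J_{ij}$ is $O(\beta^3D^{-3/2})$, and there are $ND/2$ edges. So the free energy changes by $O(D^{-1/2})$. For $\mathbb Z^d$, apply the bound to the $2d$-regular tori $(\mathbb Z/n\mathbb Z)^d$ and let $n\to\infty$.

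2. Let $\mathcal E$ be the expected maximum divided by $N\sqrt D$, and let $F$ be the zero-field free energy. Then $F-\log2\le\beta\mathcal E\le F$. Let $D\to\infty$, and then $\beta\to\infty$.

3. The free energy is convex in $\beta$. By Gaussian integration by parts its derivative is $\frac\beta2(1-\bar c)$, where $\bar c$ is the average of $\mathbb Ec_{ij}^2$ over the edges. The function $F_{\rm SK}$ is differentiable in $\beta$, with derivative $\frac\beta2(1-\int q^2\,d\mu_{\beta,h})$, where $\mu_{\beta,h}$ is the Parisi measure [P08]. When convex functions converge to a differentiable limit, their derivatives converge. ∎
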